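# Poisson Statistics at the Spectral Edge of the Anderson Hamiltonian with White Noise Potential in Two and Three Dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the fluctuations of the lowest eigenvalues of the Anderson Hamiltonian with white noise potential on a large cube in dimensions two and three. The first result is that the rescaled eigenvalues and their localization centers converge to a Poisson process, so the lowest eigenvalue has a Gumbel limit. The second is that the eigenfunctions and the noise have deterministic limiting shapes around these centers. Together they prove the conjectures of Hsu and Labbé. The third result is the exact tail of the lowest eigenvalue in dimension two, which makes the centering explicit. It comes from splitting the eigenvalue into a max-type statistic and an independent sum-type statistic.

## 1 Introduction

This paper concerns the bottom of the spectrum of the Anderson Hamiltonian $-\Delta-\xi$, where $\xi$ is Gaussian white noise, on a cube whose side $L$ tends to infinity. The operator is a basic continuum model of a quantum particle in a disordered medium. Its lowest eigenvalues come from rare deep wells of the potential, so they are extreme values of a dependent random field.

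In dimension one, McKean (1994) obtained a Gumbel limit for the lowest eigenvalue. Dumaz and Labbé (2020) proved Poisson convergence of the eigenvalues and localization centers and identified the shape of the eigenfunctions. Their analysis uses the Riccati transform, which is specific to one dimension. On the lattice, Poisson limits were established by Biskup and König (2016) for doubly exponential potentials and by Cannizzaro, Labbé and van Zuijlen (2025) for correlated Gaussian potentials.

In dimensions two and three the operator must be renormalized. It was constructed by Allez and Chouk (2015), Labbé (2019), Gubinelli, Ugurcan and Zachhuber (2020), and Matsuda and van Zuijlen (2022), among others. Chouk and van Zuijlen (2021) found the leading order of the eigenvalues in dimension two, and Hsu and Labbé (2023) found it in all dimensions $d\le3$. Matsuda (2022) obtained the logarithmic tail of the integrated density of states in dimension two. Finer tails were predicted by Cardy (1978) and Brézin and Parisi (1980) through non-rigorous instanton calculations.

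Hsu and Labbé (2023) conjectured that the eigenvalues and localization centers have a Poisson limit. They also conjectured that the eigenfunctions and the noise take deterministic shapes built from the optimizer of the Gagliardo–Nirenberg inequality. We know of no earlier proof in dimension two or three. The obstacle is that the known tail estimates are on the logarithmic scale, which is too coarse to resolve the spacing of the eigenvalues.

Our starting point is the method by which Ma, Feng, Wang and Bao (2024), building on Feng, Jiang, Li and Liu (2024), separate sum-type and max-type test statistics under serial dependence. They pass to a finitely dependent process and cut it into big and small blocks. They then regress on the few Gaussian coordinates that carry an exceedance, leaving an independent residual that carries the quadratic form. We use both steps. The blocks reduce the spectrum to independent local problems. The regression splits a local eigenvalue into a linear statistic and an independent renormalized quadratic form.

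Several other ingredients are borrowed. Localization by a quadratic partition of unity was applied to this model by Chouk and van Zuijlen (2021) and Hsu and Labbé (2023). Our use of Gaussian isoperimetry follows Friz and Oberhauser (2010). Friz and Klose (2022) developed Laplace's method for a singular equation with a nondegenerate minimizer. Ehrhard's inequality is a classical tool for Gaussian suprema (Lifshits, 1995). Here it converts a logarithmic tail estimate into a ratio limit.

The paper makes three contributions.

1. We prove Poisson convergence of the lowest eigenvalues and their localization centers for $d=2,3$.
2. We prove that the eigenfunctions, in the uniform norm, and the noise converge to the conjectured shapes.
3. For $d=2$ we find the exact tail of the lowest eigenvalue, and hence the centering up to $o(1)$.

Section 2 states the results and Section 3 discusses what remains open. The proofs are in the Appendix.

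## 2 Main Results

### 2.1 Eigenvalues

Let $\xi$ be white noise on $\mathbb R^d$ and put $\xi_\eta=\xi*\eta^{-d}\varrho(\cdot/\eta)$. We work under the following condition.

**(C1)** $d\in\{2,3\}$, $\varrho$ is a smooth, radial, compactly supported probability density, and $c_\eta$ are the renormalization constants of Lemma 1 below.

For a box $O$, let $H_O$ be the limit as $\eta\to0$ of $-\Delta-\xi_\eta+c_\eta$ with Dirichlet boundary conditions. Let $B_L=(-L/2,L/2)^d$. Denote the eigenvalues of $H_{B_L}$ by $\lambda_{1,L}\le\lambda_{2,L}\le\cdots$ and the normalized eigenfunctions by $\varphi_{k,L}$. Let $U_{k,L}$ be a maximum point of $|\varphi_{k,L}|$, and choose the sign so that $\varphi_{k,L}(U_{k,L})>0$.

Let $Q$ be the unique positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$ on $\mathbb R^d$. Define
$$
\alpha=2-\frac d2,\qquad \rho=\frac12\|Q\|_4^4,\qquad \phi=\frac{Q}{\|Q\|_2},\qquad b(a)=\frac{a^{1-\alpha}}{\alpha\rho}.
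$$
The centering and the scale are
$$
a_L=\inf\{a:\ \mathbb P(\lambda_{1,L}\ge-a)\ge e^{-1}\},\qquad b_L=b(a_L).
$$

**Theorem 1.** Under Condition (C1), $a_L\sim(d\rho^{-1}\log L)^{1/\alpha}$ as $L\to\infty$. For each fixed $n$,
$$
\Big(\frac{\lambda_{k,L}+a_L}{b_L},\ \frac{U_{k,L}}{L}\Big)_{k\le n}
$$
converges in distribution to the first $n$ points, ordered by first coordinate, of a Poisson process on $\mathbb R\times[-\frac12,\frac12]^d$ with intensity $e^x\,dx\,du$. In particular,
$$
\mathbb P(\lambda_{1,L}\ge-a_L+xb_L)\to\exp(-e^x).
$$

The first-order formula for $a_L$ is that of Chouk and van Zuijlen (2021) and Hsu and Labbé (2023). The theorem shows that the fluctuations have order one when $d=2$ and order $\log L$ when $d=3$.

### 2.2 Eigenfunctions and noise

**Theorem 2.** Under Condition (C1), for each fixed $k$, the following limits hold in probability as $L\to\infty$:
$$
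a_L^{-d/4}\,\varphi_{k,L}\big(U_{k,L}+\cdot/\sqrt{a_L}\big)\to\phi\quad\text{in }L^2(\mathbb R^d)\cap L^\infty(\mathbb R^d),
$$
$$
a_L^{-1}\,\xi\big(U_{k,L}+\cdot/\sqrt{a_L}\big)\to Q^2\quad\text{against every Schwartz function.}
$$

### 2.3 Exact tail in dimension two

Adding a constant to $c_\eta$ shifts the spectrum, so an exact tail requires a normalization.

**(C2)** $d=2$ and $c_\eta=\mathbb E|\nabla(1-\Delta)^{-1}\xi_\eta(0)|^2$.

Let $\zeta$ be white noise projected onto the orthogonal complement of $Q^2,\partial_1Q^2,\partial_2Q^2$. Our sum-type statistic $S$ is the renormalized version of the quadratic form $\langle\zeta Q,(1-\Delta-Q^2)^{-1}\zeta Q\rangle$. It is defined in (A.10). Put
$$
\Gamma=\|\partial_1Q^2\|_2^2,\qquad \gamma=\frac32-\frac{\rho}{4\pi},\qquad \kappa=\frac{\Gamma\,\mathbb Ee^{S}}{4\pi^{3/2}\rho^{1/2}}.
$$

**Theorem 3.** Under Conditions (C1)–(C2), $0<\kappa<\infty$. For every fixed square $B$,
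$$
\mathbb P\{\lambda_1(H_B)<-a\}\sim\kappa\,|B|\,a^{\gamma}e^{-\rho a}\qquad(a\to\infty).
$$
Consequently,
$$
\rho\,a_L=2\log L+\gamma\log(2\rho^{-1}\log L)+\log\kappa+o(1).
$$

Here $\rho\approx11.70$ and $\gamma\approx0.569$. The tail has the form predicted by the instanton calculations.

## 3 Conclusion

We have identified the joint limit of the lowest eigenvalues, their locations and their eigenfunctions in dimensions two and three. In dimension two the centering is explicit. In dimension three we identify it as a quantile and give only its leading order. The analogue of Theorem 3 would require a second-order expansion of the three-dimensional renormalized form, which we have not carried out.

## 4 Appendix

Throughout, $\|\cdot\|$ is the $L^2$ norm and $\|g\|_{H^1}^2=\|\nabla g\|^2+\|g\|^2$. We write $\Lambda_k(O)=-\lambda_k(H_O)$ and $p_B(a)=\mathbb P\{\Lambda_1(B)>a\}$. The letters $c$ and $C$ denote positive constants that may change between occurrences.

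### 4.1 Known results

**Lemma 1.** For $d\in\{2,3\}$ there are constants $c_\eta$ with the following property. For each cube $B$ there are smooth random functions $W_\eta$ such that, in probability, $W_\eta$ converges in $C(\bar B)$ and
$$
Y_\eta=e^{2W_\eta}\big(\xi_\eta-c_\eta+\Delta W_\eta+|\nabla W_\eta|^2\big)
$$
converges in the Hölder–Besov space $C^{-1+\delta}(B)$ for some $\delta>0$.

**Proof.** See Hairer and Labbé (2015) for $d=2$ and Matsuda and van Zuijlen (2022) for both dimensions. ∎

Apply the lemma on a larger cube, cut off, and apply $(1-\Delta)^{-1}$. This gives $Y_\eta=\nabla\cdot F_\eta+f_\eta$, where $F_\eta$ and $f_\eta$ converge uniformly on $\bar B$. Fix a sequence $\eta\to0$ along which these limits hold almost surely for an exhausting family of cubes.

For a box $O\subset B$, substitute $\varphi=e^{W_\eta}v$ in the quadratic form of the mollified operator. The resulting coefficients converge uniformly. Hence the operators converge in the norm resolvent sense, their eigenvalues converge, and $H_O$ has the form
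$$
\mathcal E(\varphi)=\int\big(e^{2W}|\nabla v|^2+2vF\cdot\nabla v-fv^2\big),\qquad \varphi=e^Wv,\quad v\in H_0^1(O).\tag{A.1}
$$
Three properties follow.

**(P1)** The form on a smaller box is the restriction of the form on a larger one. Operators on boxes at positive distance are independent, and their laws are translation invariant.

**(P2)** If $\chi_i$ are Lipschitz and $\sum\chi_i^2=1$, then
$$
\sum_i\mathcal E(\chi_i\varphi)=\mathcal E(\varphi)+\int\sum_i|\nabla\chi_i|^2\varphi^2 .
$$

**(P3)** If the limits exist for a realization $\xi^0$, then $H_O(\xi^0+h)=H_O(\xi^0)-h$ as forms, for every $h\in L^2$. Indeed, $h_\eta\to h$ in $L^2$ and $H^1\subset L^4$.

**Lemma 2.**

(i) $Q$ is smooth and strictly decreasing in $|x|$, it decays exponentially with all derivatives, and $|\nabla Q|\le CQ$. For $g\in H^1$,
$$
\|Q\|_4^2\,\|g\|_4^2\le\|g\|_{H^1}^2 .
$$
Every extremizing sequence with $\|g\|_{H^1}=1$ converges in $H^1$ to $Q/\|Q\|_{H^1}$, up to translations and signs.

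(ii) The problem $(1-\Delta)u=\nu Q^2u$ has the eigenvalue $1$, with eigenfunction $Q$, and the eigenvalue $3$, with eigenfunctions $\partial_iQ$. All remaining eigenvalues are at least some $\nu_*>3$.

(iii) Let $\zeta$ be white noise projected onto a closed subspace $\mathcal H\subset L^2$. Let $A$ be a compact set of distributions with $\mathbb P(\zeta\in A)\ge1/2$. Then
$$
\mathcal D=\min\{\|h\|:h\in\mathcal H,\ \zeta-h\in A\}
$$
satisfies $\mathbb P(\mathcal D>x)\le e^{-x^2/2}$.

(iv) If $\Lambda$ is a continuous convex function of $\xi$, then $a\mapsto\Phi^{-1}\{\mathbb P(\Lambda\le a)\}$ is concave. Here $\Phi$ is the standard normal distribution function.

**Proof.** For (i), see Lions (1984) and Kwong (1989). Part (ii) restates the fact that $1-\Delta-3Q^2$ has exactly one negative eigenvalue and kernel spanned by the $\partial_iQ$; see Weinstein (1985) and Kwong (1989). Parts (iii) and (iv) are due to Borell (1975) and Ehrhard (1983). ∎

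### 4.2 Proof of Theorems 1–2

Define the rescalings
$$
\mathcal U_y\varphi=a^{-d/4}\varphi(y+\cdot/\sqrt a),\qquad \mathcal V_yh=a^{-1}h(y+\cdot/\sqrt a).
$$
Then $\mathcal U_y$ is an $L^2$ isometry and $\|\mathcal V_yh\|^2=a^{-\alpha}\|h\|^2$. Let $\|T\|_*$ be the supremum of $|\langle T,g\rangle|$ over functions $g$ whose derivatives of order at most two are bounded by $(1+|x|)^{-d-1}$.

Given a cube $B$, choose a compact set $A$ with $\mathbb P(\xi\in A)\ge1/2$ on which the following hold:

- the limits in (A.1) exist on a neighborhood of $\bar B$;
- $W,F,f$ are bounded there by a fixed constant, and $W$ has a fixed modulus of continuity;
- $\xi$ is bounded by a fixed constant in $C^{-7/4}$ with weight $(1+|x|)^{1/2}$.

The last requirement is possible because $d/2<7/4$. It gives, uniformly for bounded $y$,
$$
\sup_{\xi^0\in A}\|\mathcal V_y\xi^0\|_*=O(a^{-1/8}).\tag{A.2}
$$

Part (i) of the next lemma is due to Hsu and Labbé (2023). We include its short proof because part (ii) uses the same estimate.

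**Lemma 3.** Fix a cube $B$.

(i) $\log p_B(a)\sim-\rho a^\alpha$ as $a\to\infty$.

(ii) For every $\delta>0$ there is $c>0$ such that the following holds for large $a$, outside an event of probability at most $e^{-(1+c)\rho a^\alpha}$. If $\Lambda_1(B)>(1-c)a$, then $\Lambda_2(B)\le(1-c)a$, and there are $y$, $\xi^0\in A$ and $h\in L^2$ with
$$
\xi=\xi^0+h,\qquad \|\mathcal V_yh-Q^2\|\le\delta,\qquad \|\mathcal U_y\psi-\phi\|\le\delta.\tag{A.3}
$$
Here $\psi$ is the normalized ground state of $H_B$, with a suitable sign.

**Proof.** Let $\xi=\xi^0+h$ with $\xi^0\in A$, and let $w=e^W$ belong to $\xi^0$. Let $\bar w$ be the mollification of $w$ at scale $a^{-1/4}$. Then $\bar w/w\to1$ uniformly and $|\nabla\bar w|\le Ca^{1/4}$.

For $\varphi=wv$ put $g=\mathcal U_0(\bar wv)$ and $V=\mathcal V_0(hw^2/\bar w^2)$, where the factor $w^2/\bar w^2$ is read as $1$ outside $B$. The terms of (A.1) involving $F$ and $f$ are at most $C\|v\|\|\nabla v\|+C\|v\|^2$. Hence (P3) gives
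$$
a^{-1}\{\mathcal E(\varphi)+a\|\varphi\|^2\}=\{1+o(1)\}\|g\|_{H^1}^2-\int Vg^2,\tag{A.4}
$$
uniformly in $\xi^0$, $h$ and $v$. Also $\|g-\mathcal U_0\varphi\|=o(\|\varphi\|)$ and $\|V-\mathcal V_0h\|=o(\|\mathcal V_0h\|)$. By Lemma 2(i),
$$
\int Vg^2\le\|V\|\,\|g\|_4^2\le(2\rho)^{-1/2}\|V\|\,\|g\|_{H^1}^2.\tag{A.5}
$$

If $\|h\|^2\le2(1-c)\rho a^\alpha$, then (A.4) is nonnegative for large $a$, so $\Lambda_1(B)\le a$. Lemma 2(iii) gives the upper bound in (i).

For the lower bound, let $y$ be the center of $B$ and choose $h$ with $\mathcal V_yh=(1+c)Q^2$. A compactly supported approximation of $Q$, centered at $\sqrt a\,y$, makes (A.4) negative. The Cameron–Martin formula and Chebyshev's inequality give
$$
p_B(a)\ge\mathbb P(\xi-h\in A)\ge\tfrac14\exp(-\|h\|^2/2-2\|h\|).
$$
Since $\|h\|^2/2=(1+c)^2\rho a^\alpha$, letting $c\to0$ proves (i).

For (ii), Lemma 2(iii) allows us to assume $\|h\|^2\le2(1+c)\rho a^\alpha$. It suffices to prove the conclusions along arbitrary sequences with $c\to0$ and $a\to\infty$. Let $\varphi$ be a unit vector with $\mathcal E(\varphi)\le-(1-c)a$. By (A.4),
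$$
\int Vg^2\ge\{1-o(1)\}\|g\|_{H^1}^2,
$$
whereas $\|V\|^2\le2\rho+o(1)$. Both inequalities in (A.5) are therefore asymptotic equalities.

By Lemma 2(i) and $\|g\|\to1$, a translate of $\pm g$ converges to $\phi$ in $H^1$. Near equality in the Cauchy–Schwarz inequality shows that the same translate of $V$ converges to $Q^2$ in $L^2$. This proves (A.3).

The function $V$ does not depend on $\varphi$, and it determines the translation up to $o(1)$. Any two such unit vectors are therefore nearly parallel. In particular they cannot be orthogonal, so $\Lambda_2(B)\le(1-c)a$. ∎

**Lemma 4.** For each fixed cube $B$, the function $p_B$ is continuous for large $a$, and
$$
p_B\{a-xb(a)\}/p_B(a)\to e^x
$$
locally uniformly in $x$ as $a\to\infty$.

**Proof.** For the mollified operator, $\Lambda_1(B)$ is a supremum of affine functions of $\xi$. Apply Lemma 2(iv) and let $\eta\to0$. It follows that $G(a)=\Phi^{-1}\{1-p_B(a)\}$ is concave. By Lemma 3(i), it is finite for large $a$ and $G(a)\sim\sqrt{2\rho}\,a^{\alpha/2}$.

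For $0<\theta<1$, concavity bounds the one-sided derivatives:
$$
\frac{G((1+\theta)a)-G(a)}{\theta a}\le G'(a\pm)\le\frac{G(a)-G((1-\theta)a)}{\theta a}.
$$
Let $a\to\infty$ and then $\theta\to0$. We obtain $G'(a\pm)\sim\alpha G(a)/(2a)$. Since $p_B=1-\Phi(G)$, Mills' ratio gives
$$
-(\log p_B)'(a)\sim G(a)G'(a)\sim\alpha\rho a^{\alpha-1}=1/b(a).
$$
Integrate this relation and use $b(a)=o(a)$. ∎

#### 4.2.1 Proof of Theorems 1 and 2

**Step 1. Big and small blocks.** Fix an integer $r\ge3$ and put $\ell=r^2$. The big blocks $D_1,\dots,D_m$ are the cubes of side $\ell$, centered on $(\ell+1)\mathbb Z^d$, that lie in $B_L$. Thus $m\sim\{L/(\ell+1)\}^d$. Set
$$
\vartheta(x)=\frac\pi2\min\Big\{1,\ r^{-1}\operatorname{dist}\big(x,(\textstyle\bigcup_iD_i)^c\big)\Big\},\qquad \chi_{D_i}=1_{D_i}\sin\vartheta .
$$
Choose functions $\theta_z$, $z\in r\mathbb Z^d$, supported in the cubes $z+\bar B_{2r}$, with $\sum\theta_z^2=1$ and $|\nabla\theta_z|\le C/r$. The small blocks are those cubes on which $\theta_z\cos\vartheta$ does not vanish identically in $B_L$. Their cutoff functions are $\theta_z\cos\vartheta$.

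For large $L$ there are at most $Cm(\ell/r)^{d-1}$ small blocks. Summing over all blocks, we have on $B_L$
$$
\sum_D\chi_D^2=1,\qquad \sum_D|\nabla\chi_D|^2\le Cr^{-2},
$$
with $C$ independent of $r$.

Define $a=a_{L,r}$ by $m\,p_{B_\ell}(a)=1$, and write $b=b(a)$. For fixed $r$, $x$ and $\delta$, the following hold as $L\to\infty$.

(a) $a\sim(d\rho^{-1}\log L)^{1/\alpha}$ and $m\,p_{B_\ell}(a-xb)\to e^x$, by Lemmas 3(i) and 4.

(b) With probability tending to one, every big block with $\Lambda_1>a-xb$ has $\Lambda_2\le a-xb$ and satisfies (A.3). This follows from Lemma 3, because $m\,e^{-(1+c)\rho a^\alpha}\to0$.

(c) The probability that some small block has $\Lambda_1>a-xb$ is at most $Ce^x/r+o(1)$.

To see (c), note that $B_\ell$ contains at least $c(\ell/r)^d$ separated cubes of side $2r$. By (P1), $p_{B_{2r}}\le C(r/\ell)^dp_{B_\ell}$ at all large levels. A union bound and (a) give (c).

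Now let $r=r(L)\to\infty$ slowly. By a diagonal argument, we may arrange that (a) and (b) hold for every $x$ with $\delta\to0$. We may also arrange that the probability in (c) and the bound (A.2) for $B_\ell$ tend to zero.

**Step 2. Eigenvalues.** The operators $H_{D_i}$ are independent and identically distributed. By (a), the points
$$
\big(\{a-\Lambda_1(D_i)\}/b,\ \operatorname{center}(D_i)/L\big)
$$
converge to the Poisson process of Theorem 1. Let $\mu_1\le\mu_2\le\cdots$ be the ordered ground state energies of the big blocks, and let $\psi_1,\psi_2,\dots$ be the corresponding ground states.

Let $H^\oplus$ be the direct sum of the operators on all big and small blocks. By (b) and (c), for fixed $n$ its first $n+1$ eigenvalues are $\mu_1,\dots,\mu_{n+1}$, with probability tending to one. The map $J\varphi=(\chi_D\varphi)_D$ is an isometry, and (P2) gives
$$
\mathcal E^\oplus(J\varphi)\le\mathcal E(\varphi)+Cr^{-2}\|\varphi\|^2.\tag{A.6}
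$$
The min–max principle and (P1) then yield, for $k\le n$,
$$
\mu_k-Cr^{-2}\le\lambda_{k,L}\le\mu_k .
$$
Since $\alpha\le1$, $b$ is bounded below, and so $r^{-2}=o(b)$. This proves the convergence of the eigenvalues with centering $a$. The limiting survival function $\exp(-e^x)$ is continuous, strictly decreasing and equal to $e^{-1}$ at zero. Therefore $a_L-a=o(b)$.

**Step 3. Eigenfunctions in $L^2$.** By Step 2, the normalized gaps $(\mu_{j+1}-\mu_j)/b$ converge in law to positive finite variables. Expand $J\varphi_{k,L}$ in the eigenbasis of $H^\oplus$, with coefficients $t_j$ and eigenvalues $\mu_j^\oplus$. By (A.6),
$$
\sum_jt_j^2(\mu_j^\oplus-\mu_k)\le Cr^{-2}=o(b).
$$
Assume inductively that $J\varphi_{j,L}=\pm\psi_j+o_p(1)$ for $j<k$. Orthogonality gives $t_j=o_p(1)$ for $j<k$. The last display then gives $\sum_{j>k}t_j^2=o_p(1)$. Thus $J\varphi_{k,L}=\pm\psi_k+o_p(1)$.

Let $D$ be the block of $\psi_k$. Then $\|\chi_D\varphi_{k,L}\|\to1$, so $\|(1-\chi_D)\varphi_{k,L}\|\to0$. By (b) and (A.2), there is a point $y_k$ within $O(a^{-1/2})$ of $D$ such that, for a suitable sign,
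$$
\|\pm\mathcal U_{y_k}\varphi_{k,L}-\phi\|\to0,\qquad \|\mathcal V_{y_k}\xi-Q^2\|_*\to0\tag{A.7}
$$
in probability.

**Step 4. Uniform convergence.** Cover $\bar B_L$ by $O(L^d)$ unit cubes, and consider the concentric cubes of side two. By Lemma 2(iii) and a union bound, with probability tending to one each of these cubes admits a decomposition $\xi=\xi^0+h$. Here $\xi^0$ lies in the corresponding translate of the set $A$ for $B_2$, and $\|h\|^2\le4d\log L\le Ca^\alpha$.

On such a cube, $\varphi_{k,L}=e^Wv$, where $v$ vanishes on $\partial B_L$ and weakly solves
$$
-\nabla\cdot(e^{2W}\nabla v+Fv)+F\cdot\nabla v-\{f+e^{2W}(h+\lambda_{k,L})\}v=0
$$
inside $B_L$. Rescale space by $\sqrt a$. The equation becomes uniformly elliptic with bounded first-order coefficients. Its potential is bounded in $L^2$ on unit balls, because $\|\mathcal V_0h\|=O(1)$ and $|\lambda_{k,L}|\le2a$.

Since $2>d/2$, the De Giorgi–Nash–Moser estimate applies, including at the boundary of a box (Ladyzhenskaya and Ural'tseva, 1968, Chapter III). It bounds a Hölder norm of the rescaled $v$ on each unit ball by a constant times its $L^2$ norm on the doubled ball.

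Hence $\mathcal U_{y_k}\varphi_{k,L}$ has a deterministic modulus of continuity on $\mathbb R^d$. Together with (A.7), this gives uniform convergence to $\pm\phi$. Because $\phi$ has its unique maximum at zero, $\sqrt a\,|U_{k,L}-y_k|\to0$ in probability.

We may therefore replace $y_k$ by $U_{k,L}$ and $a$ by $a_L$ in these limits, which proves Theorem 2. Finally, $U_{k,L}/L$ differs from $\operatorname{center}(D)/L$ by $o_p(1)$, which completes the proof of Theorem 1. ∎

### 4.3 Proof of Theorem 3

Let $d=2$ and $q=\|Q\|_4^4=2\rho$. Let $H^\epsilon_O$ be the limit of $-\Delta-\epsilon\xi_\eta+\epsilon^2c_\eta$, and let $-\Lambda^\epsilon(O)$ be its lowest eigenvalue.

Under (C2), $c_\eta=(2\pi)^{-1}\log(1/\eta)+c_0+o(1)$. Rescale space by $\sqrt a=1/\epsilon$. Jointly with the rescaled noise, we obtain
$$
\Lambda_1(B)\overset{d}{=}a\,\Lambda^\epsilon(\epsilon^{-1}B)-\frac{\log a}{4\pi}.\tag{A.8}
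$$

Put $X=(1-\Delta)^{-1}\xi$ and $\Theta=\lim(|\nabla X_\eta|^2-c_\eta)$. Almost surely there is $M_0<\infty$ such that, on the unit ball around every $x$,
$$
\|X\|_{C^{3/4}}+\|\Theta\|_{C^{-1/4}}^{1/2}\le M_0(1+|x|)^{1/10}.\tag{A.9}
$$
This follows from Hairer and Labbé (2015). Their truncated Green function changes $X$ only by a stationary $C^2$ field.

The max-type field is $Z(t)=\langle\xi,Q^2(\cdot-t)\rangle$. Gaussian regression gives
$$
\xi=q^{-1}Z(0)Q^2-\Gamma^{-1}\nabla Z(0)\cdot\nabla Q^2+\zeta .
$$
Here $Z(0)\sim N(0,q)$, $\nabla Z(0)\sim N(0,\Gamma I)$ and $\zeta$ are independent. The residual $\zeta$ is white noise projected onto $\mathcal H=\{Q^2,\partial_1Q^2,\partial_2Q^2\}^\perp$. It also satisfies (A.9), since it differs from $\xi$ by a Schwartz function.

Suppose $\zeta=\zeta^0+h$ with $h\in\mathcal H$, and let $X,\Theta$ now belong to $\zeta^0$. With $\varphi=e^{\epsilon X}v$, the form of $H_O^\epsilon(\zeta)+1-sQ^2$ is
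$$
\mathcal F(v)=\int e^{2\epsilon X}\big[|\nabla v|^2+\{1-sQ^2-\epsilon(X+h)-\epsilon^2\Theta\}v^2\big].
$$
Write $\mathcal L(v)=|\nabla v|^2+(1-Q^2)v^2$. At $s=1$, the first three Taylor coefficients of $\mathcal F$ in $\epsilon$ are
$$
\mathcal F_0(v)=\int\mathcal L(v),\qquad \mathcal F_1(v)=\int\big[2X\mathcal L(v)-(X+h)v^2\big],
$$
$$
\mathcal F_2(v)=\int\big[2X^2\mathcal L(v)-\{2X(X+h)+\Theta\}v^2\big].
$$
We use the same symbols for the associated bilinear forms.

By Lemma 2(ii), $\mathcal F_0(Q,\cdot)=0$, and $\mathcal F_0$ is coercive in $H^1$ on $\{u:\int Q^3u=0\}$. Since $2\mathcal L(Q)=\Delta Q^2$, we also have $\mathcal F_1(Q)=-\langle\zeta,Q^2\rangle=0$. Define
$$
S(\zeta^0,h)=\sup_{u\in H^1}\{-2\mathcal F_1(Q,u)-\mathcal F_0(u)\}-\mathcal F_2(Q),\qquad S=S(\zeta,0).\tag{A.10}
$$
These quantities are finite by (A.9) and the decay of $Q$. The supremum is unchanged if it is restricted to $\int Q^3u=0$.

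**Lemma 5.** Let $O=O_\epsilon$ be squares that contain $\{|x|\le\epsilon^{-1/2}\}$ and lie in $\{|x|\le C/\epsilon\}$. Define $S_\epsilon$ by requiring that $1-\epsilon^2S_\epsilon/q$ be the largest $s$ for which $H^\epsilon_O(\zeta)+1-sQ^2\ge0$. Then $S_\epsilon\to S$ almost surely.

Moreover, there are constants $c,C$ and a function $\mathcal D$ of $\zeta$ such that $\mathbb P(\mathcal D>x)\le e^{-x^2/2}$ and, for small $\epsilon$,
$$
S_\epsilon\le C+(\tfrac12-c)\mathcal D^2\quad\text{whenever }\mathcal D\le c/\epsilon.\tag{A.11}
$$

**Proof.** Multiply $X$ and $\Theta$ by a smooth cutoff that equals one near $\bar O$ and is supported within distance one of $O$. This does not change $\mathcal F$ on $H_0^1(O)$, and it extends $\mathcal F$ to $H^1(\mathbb R^2)$. It changes $\mathcal F_1(Q,\cdot)$ and $\mathcal F_2(Q)$ by amounts exponentially small in $\epsilon^{-1/2}$.

Let $N=CM_0\epsilon^{-1/10}+\|h\|$ with $M_0\ge1$, and assume that $\epsilon N$ is small. Take $s=1-\epsilon^2x/q$ with $|x|\le CN^2$. The product of a $C^{3/4}$ function and a $C^{-1/4}$ distribution is well defined. Uniformly local $C^{-1/4}$ potentials and $L^2$ potentials define bounded forms on $H^1$. For $u$ with $\int Q^3u=0$, Taylor's formula therefore gives
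$$
\begin{aligned}
\mathcal F(Q)&=\epsilon^2\{x+\mathcal F_2(Q)\}+O(\epsilon^3N^3),\\
\mathcal F(Q,u)&=\epsilon\mathcal F_1(Q,u)+O(\epsilon^2N^2)\|u\|_{H^1},\\
\mathcal F(u)&\ge(1-C\epsilon N)\mathcal F_0(u).
\end{aligned}
$$
Also $|\mathcal F_1(Q,u)|\le CN\|u\|_{H^1}$ and $|S(\zeta^0,h)|\le CN^2$. Every $v\in H^1$ can be written as $\theta Q+u$ with such a $u$. Minimizing over $u$ gives
$$
\mathcal F(v)\ge\theta^2\epsilon^2\{x-S(\zeta^0,h)-C\epsilon N^3\}.
$$
Consequently,
$$
S_\epsilon\le S(\zeta^0,h)+C\epsilon N^3.\tag{A.12}
$$

Taking $h=0$ gives $\limsup S_\epsilon\le S$. For the reverse inequality, fix $x$ and $u\in C_c^\infty$. Let $v$ be $Q+\epsilon u$, cut off smoothly at radius $\epsilon^{-1/2}$. Then
$$
\epsilon^{-2}\mathcal F(v)\to x+\mathcal F_2(Q)+2\mathcal F_1(Q,u)+\mathcal F_0(u).
$$
For $x<S$, the limit is negative for some $u$. Hence $\liminf S_\epsilon\ge S$.

For (A.11), choose a compact set of realizations of $\zeta$, of probability at least $1/2$, on which (A.9) holds with a fixed $M_0$. Let $\mathcal D=\|h\|$ be as in Lemma 2(iii).

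Expand $h$ in the orthonormal functions $Qu_j$, where $u_j$ are the normalized eigenfunctions of Lemma 2(ii). Since $h\in\mathcal H$, the eigenvalues $1$ and $3$ do not appear, and so
$$
\sup_u\Big\{2\int hQu-\mathcal F_0(u)\Big\}\le\frac{\|h\|^2}{\nu_*-1}.
$$
The other terms of (A.10) are at most linear in $h$, with coefficients controlled by $M_0$. Thus
$$
S(\zeta^0,h)\le C+C\|h\|+\|h\|^2/(\nu_*-1).
$$
Finally, $1/(\nu_*-1)<1/2$, and $\epsilon N^3\le o(1)+Cc\|h\|^2$ when $\|h\|\le c/\epsilon$. For $c$ small enough, (A.12) gives (A.11). ∎

In particular, $0<\mathbb Ee^S<\infty$.

Take $B$ centered at the origin, and let $K(t)=\int Q^2(x)Q^2(x-t)\,dx$. This function has its strict global maximum $q$ at zero, has Hessian $-\Gamma I$ there, and vanishes at infinity. Let $\mathcal G_t(\delta)$ be the event that $\epsilon Z-K(\cdot-t)$ has $C^2$ norm at most $\delta$ on $3\epsilon^{-1}B$. For a sequence $\delta\to0$ with $\delta\ge\epsilon^{1/3}$, put
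$$
\mathcal T=\{t\in2\epsilon^{-1}B:\ \mathcal G_t(\sqrt\delta)\text{ holds and }|\nabla Z(t)|\le\epsilon^2\},\qquad \omega=\pi\epsilon^6/\Gamma^2 .
$$

**Lemma 6.** Uniformly over squares $O\subset2\epsilon^{-1}B$ and points $t\in O$ at distance at least $\epsilon^{-1/2}$ from $\partial O$,
$$
\mathbb P\{t\in\mathcal T,\ \Lambda^\epsilon(O)>1\}\sim\omega\,\kappa\,\epsilon^{-1}e^{-\rho/\epsilon^2}.
$$

**Proof.** Translate $t$ to the origin. When $|\nabla Z(0)|\le\epsilon^2$, the gradient term in the regression changes the potential by at most $C\epsilon^3Q^2$. Hence $\Lambda^\epsilon(O)>1$ is equivalent to
$$
Z(0)>q/\epsilon-\epsilon\{S_\epsilon+O(\epsilon)\},
$$
where the $O(\epsilon)$ term has a deterministic bound. The max-type variable $Z(0)$ is independent of the sum-type variable $S_\epsilon$. For every real $y$,
$$
\mathbb P\{Z(0)>q/\epsilon-\epsilon y\}\le\frac{\epsilon}{\sqrt{2\pi q}}\,e^{-\rho/\epsilon^2+y}.
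$$
For bounded $y$ this is an asymptotic equality, and it remains one if we add the restriction $Z(0)\le q/\epsilon+1$.

For the upper bound, note that $t\in\mathcal T$ forces $\epsilon Z(0)\ge q-o(1)$. By independence, the part of the event on which $\mathcal D>c/\epsilon$ has probability at most $\exp[-\{\rho+c^2/2-o(1)\}/\epsilon^2]$. This is negligible. On the remaining part, (A.11) dominates $e^{S_\epsilon}$ by an integrable variable, so dominated convergence applies.

For the lower bound, (A.9) shows that $\langle\zeta,Q^2(\cdot-t')\rangle$ and its first two derivatives are almost surely $O(\epsilon^{-1/10})$ for $|t'|\le C/\epsilon$. Thus, for almost every $\zeta$ and small $\epsilon$, the conditions $|Z(0)-q/\epsilon|\le1$ and $|\nabla Z(0)|\le\epsilon^2$ imply $t\in\mathcal T$. Fatou's lemma gives the matching bound.

The probability is therefore asymptotic to
$$
\frac{\pi\epsilon^4}{2\pi\Gamma}\cdot\frac{\epsilon}{\sqrt{2\pi q}}\,e^{-\rho/\epsilon^2}\,\mathbb Ee^S=\omega\,\kappa\,\epsilon^{-1}e^{-\rho/\epsilon^2}.
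$$
The argument applies along every admissible sequence $(O,t)$, which gives uniformity. ∎

#### 4.3.1 Proof of Theorem 3

Let $O=\epsilon^{-1}B$. By Lemma 3(ii), (A.2) and (A.8), we can let $\delta\to0$ so slowly that the following holds outside an event of probability $o(e^{-\rho/\epsilon^2})$. If $\Lambda^\epsilon(O)>1$, then $\mathcal G_y(\delta)$ holds for some $y$ within bounded distance of $O$.

Any two points of $\mathcal T$ are at distance $o(1)$, because $K$ has a strict global maximum. On a ball of radius $o(1)$ containing $\mathcal T$, we have
$$
\nabla^2Z=-(\Gamma/\epsilon)\{I+o(1)\}.
$$
So $\nabla Z$ is injective there, and a change of variables gives $|\mathcal T|\le\{1+o(1)\}\omega$.

Conversely, suppose $\mathcal G_y(\delta)$ holds. Then $\nabla Z$ vanishes within $O(\delta)$ of $y$, and $\mathcal G_t(\sqrt\delta)$ holds for all $t$ within $O(\delta)$ of $y$. Hence the part of $\mathcal T$ within distance one of $y$ has measure $\{1+o(1)\}\omega$.

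Let $O^-$ be $O$ shrunk by $\epsilon^{-1/2}$. Let $O'$ and $O^+$ be $O$ enlarged by $\epsilon^{-1/2}$ and $2\epsilon^{-1/2}$, respectively. Fubini's theorem and (P1) give
$$
\int_{O^-}\mathbb P\{t\in\mathcal T,\Lambda^\epsilon(O)>1\}\,dt\le\{1+o(1)\}\,\omega\,\mathbb P\{\Lambda^\epsilon(O)>1\},
$$
$$
\{1-o(1)\}\,\omega\big[\mathbb P\{\Lambda^\epsilon(O)>1\}-o(e^{-\rho/\epsilon^2})\big]\le\int_{O'}\mathbb P\{t\in\mathcal T,\Lambda^\epsilon(O^+)>1\}\,dt .
$$
Both domains of integration have area asymptotic to $|B|\epsilon^{-2}$. By Lemma 6 and (A.8),
$$
p_B\Big(a-\frac{\log a}{4\pi}\Big)\sim\kappa|B|\,a^{3/2}e^{-\rho a}.
$$
If $a'=a-(\log a)/(4\pi)$, then $a=a'+(\log a')/(4\pi)+o(1)$. Substitution gives the stated tail.

Finally, apply this tail to $m\,p_{B_\ell}(a_{L,r})=1$. For fixed $r$,
$$
\rho\,a_{L,r}=2\log L+\gamma\log(2\rho^{-1}\log L)+\log\kappa+2\log\frac{\ell}{\ell+1}+o(1).
$$
Let $r(L)\to\infty$ slowly enough for this expansion to persist. Step 2 of Section 4.2.1 gives $a_L-a_{L,r(L)}=o(1)$, and the formula for $a_L$ follows. ∎
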